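\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\keywords{Weak Hilbert sixteenth problem, cubic Hamiltonian, Abelian integral, Wronskian, Chebyshev system}
\begin{document}
\title{Zeros of Abelian integrals for cubic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $Z(3,n)$ be the maximal number of zeros of the integral of a polynomial one-form of degree $n$ over a family of ovals of a cubic Hamiltonian. It was known that $Z(3,2)=2$ and $Z(3,n)\le5n+15$. We settle the next two cases of the weak Hilbert sixteenth problem for cubic Hamiltonians: $Z(3,3)=5$ and $Z(3,4)=6$. We count zeros before the usual second-order reduction. The key step is a strict comparison between the real and imaginary parts of an elliptic period. In arbitrary degree we prove $9\lfloor n/6\rfloor-2\le Z(3,n)\le(11n+20)/6$. In particular, the number of zeros can exceed the dimension of the space of integrals by an amount linear in $n$.
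\end{abstract}
\maketitle

\section{Introduction}

The limit cycles in Hilbert's sixteenth problem are most accessible near Hamiltonian systems. Let $H(x,y)$ be a real polynomial of degree $m$, and let $\gamma(h)\subset\{H=h\}$, $h_0<h<h_1$, be a maximal continuous family of ovals. Let $\omega$ be a real one-form whose coefficients are polynomials of degree at most $n$. Up to sign, the first Melnikov function of $dH+\varepsilon\omega=0$ is the Abelian integral
\[
I(h)=\oint_{\gamma(h)}\omega .
\]
If $I\not\equiv0$, its zeros, counted with multiplicity, bound the number of limit cycles born from the ovals. Let $Z(m,n)$ be the largest number of distinct zeros in $(h_0,h_1)$ of such an integral $I\not\equiv0$. Finding $Z(m,n)$ is Arnold's weak Hilbert sixteenth problem~\cite{Arnold}. Explicit general bounds were given in~\cite{BNY,BD}.

We restrict attention to $m=3$, that is, to quadratic Hamiltonian vector fields. The equality $Z(3,2)=2$ results from the work of several authors, among them Horozov and Iliev~\cite{HI94}, Gavrilov~\cite{G01}, and Li and Zhang~\cite{LZ}; see~\cite{CLLZ} for a unified proof. For $n\ge3$, sharp bounds are known for special Hamiltonians. Petrov~\cite{Petrov} treated $y^2+x^3-x$, and Gavrilov~\cite{G99} treated reversible cubics with one center and one saddle. For arbitrary cubics, the best estimate known to us is that of Horozov and Iliev~\cite{HI98},
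\[
Z(3,n)\le5n+15 .
\]

In the other direction, Han, Yang and Yu~\cite{HYY} found a cubic $H$ and a cubic $\omega$ for which $I$ has five zeros near the center. Using computer algebra, Yu and Han~\cite{YH} obtained $\lfloor4(n+1)/3\rfloor$ such zeros for each $n$ with $3\le n\le20$. In particular,
\begin{equation}\label{eq:known}
Z(3,3)\ge5,\qquad Z(3,4)\ge6 .
\end{equation}
Our main result is that these two bounds are the exact values.

\begin{theorem}\label{thm:main}
We have $Z(3,3)=5$ and $Z(3,4)=6$. The upper bounds remain valid when zeros are counted with multiplicity.
\end{theorem}

Thus a cubic perturbation of a quadratic Hamiltonian system, with nonzero first Melnikov function, produces at most five limit cycles from a period annulus. A quartic one produces at most six. In arbitrary degree we improve both the upper and the lower bound.

\begin{theorem}\label{thm:general}
For every $n\ge2$,
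\[
9\Bigl\lfloor\frac n6\Bigr\rfloor-2\le Z(3,n)\le\frac{11n+20}{6}.
\]
\end{theorem}

Call a cubic \emph{generic} if its highest homogeneous part has three distinct complex linear factors and it has four distinct complex critical values. Put
\[
\nu=\frac{n+1}3,\qquad \kappa=\lfloor\nu\rfloor .
\]
For generic $H$ the integrals form a space of dimension $n+\kappa\sim4n/3$. The lower bound in Theorem~\ref{thm:general} grows like $3n/2$, so these spaces are not Chebyshev with any bounded accuracy. Also, $Z(3,24)\ge34$, so the formula $\lfloor4(n+1)/3\rfloor$ does not give $Z(3,n)$ in general. Our examples have two centers. With three saddles the excess stays bounded.

\begin{theorem}\label{thm:saddles}
If a generic cubic $H$ has three saddles and $I\not\equiv0$, then $I$ has at most $4\kappa+2$ zeros in $(h_0,h_1)$, counted with multiplicity.
\end{theorem}

The exact value of $Z(3,n)$ for $n\ge5$ remains open.

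The proofs in~\cite{HI98,G01} differentiate $I$ until the residues at infinity disappear, and Rolle's theorem then allows additional zeros. Meng and Zhao~\cite{MZ} recently removed a loss of this kind for quadratic centers of codimension four. They work with ratios of elliptic integrals before the second-order reduction, and prove a Wronskian inequality by a comparison that excludes a first zero. We follow them in counting zeros before the reduction. Our spaces are not Chebyshev, so we work with boundary values on a branch cut. There a Wronskian limits the turning points of the argument of a period, and a polynomial invariant excludes a first crossing of its real and imaginary parts. Dividing by a period and passing to the cut is Petrov's method~\cite{Petrov}. The determinants that arise on the cut were used for cubic Hamiltonians by Gavrilov~\cite{G99,G01}.

Section~\ref{sec:outline} outlines the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:prelim} gathers the tools. Section~\ref{sec:comparison} contains the comparison argument. Sections~\ref{sec:upper} and~\ref{sec:lower} treat arbitrary degree. The three theorems are proved in Section~\ref{sec:proofs}.

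\section{Reduction and outline of the proof}\label{sec:outline}

We work with generic $H$ and recover the other cubics by approximation in Section~\ref{sec:proofs}.

\subsection{Generic Hamiltonians}

The ovals are periodic orbits of a quadratic system, so they surround exactly one critical point $P_0$, a nondegenerate center~\cite{Coppel}. Changing the sign of $H$, we assume that $P_0$ is a minimum. Then $H(P_0)=h_0$ and $I(h_0)=0$. For generic $H$ the ovals end at a loop through a saddle on the level $h_1$; see~\cite{HI94}.

Let $P$ be another real critical point. On the line $P_0P$, the function $H$ is a cubic that increases from a local minimum at $P_0$ to a local maximum at $P$. Hence $P$ is not a minimum of $H$. Moreover $H(P)\ge h_1$, since otherwise the segment $P_0P$ would lie inside an oval. Similarly, $H$ has at most one local maximum, and its value is the largest real critical value. So there are three types:
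\begin{itemize}
\item[I.] $h_0<h_1<h_2<h_3$, and $h_1,h_2,h_3$ belong to saddles;
\item[II.] $h_0<h_1<h_2<h_3$, where $h_1,h_2$ belong to saddles and $h_3$ to a maximum;
\item[III.] $h_2=\overline{h_3}$ and $\Im h_2>0$.
\end{itemize}
In types I and II put $\Sigma_j=(h_j,h_{j+1})$, with $h_4=\infty$. In type III put $\Sigma_0=(h_0,h_1)$ and $\Sigma_1=(h_1,\infty)$.

\subsection{Reduction to a ratio of integrals}

Let $J(h)>0$ be the period of $\gamma(h)$. We shall see that $I$ and $J$ extend holomorphically to $\mathcal D=\mathbb C\setminus[h_1,\infty)$, where $J$ has no zeros. Values on a cut are always taken from above.

Let $n\in\{3,4\}$. Since $I(h_0)=0$, it suffices to show that $I'$ has at most $n+2$ zeros. In type III a count for $I''$ is enough. In types I and II we work directly with
\[
G=I'/J .
\]
Its zeros in $\mathcal D$ are controlled by the sign changes of $\Im G$ on the cut, and we need the following bound.

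\begin{theorem}\label{thm:four}
Let $H$ be of type I or II, and let $n\le4$. Then $\Im G$ changes sign at most four times on $(h_1,\infty)$.
\end{theorem}

\subsection{The comparison inequality}

Write $J=X+iY$ on the real axis. Up to a positive factor, $\Im G$ is a constant plus a Cauchy integral of linear combinations of $X$ and $Y$. In type I a rule of signs then proves Theorem~\ref{thm:four}. Type II requires the next result.

\begin{theorem}\label{thm:comparison}
In type II we have $0<Y<X$ on $\Sigma_1$ and $0<X<Y$ on $\Sigma_3$. For every $\lambda>0$, the function $X-\lambda Y$ changes sign at most twice on each of these intervals.
\end{theorem}

\section{Preliminary results}\label{sec:prelim}

\subsection{Periods and Wronskians}

For a cycle $z$ on a regular complex level curve, put
\[
I_z=\oint_z\omega,\qquad J_z=\oint_z\frac{dx\wedge dy}{dH},\qquad F_z=I_z^{(\kappa+1)}.
\]
We orient $\gamma$ so that $J=J_\gamma$. Write $z\equiv z'$ if the two cycles are homologous on the projective closure, which is an elliptic curve. We use the following standard facts for generic $H$; see~\cite{AGV}, \cite[\S26]{IY} and~\cite{G98}.

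\begin{itemize}
\item[(P1)] Let $v$ vanish at $h_j$. With a suitable sign of the intersection form, a counterclockwise loop about $h_j$ acts by $T_vz=z+\langle z,v\rangle v$. The functions $I_v$ and
\[
I_z-\frac{\langle z,v\rangle}{2\pi i}\,I_v\log(h-h_j)
\]
are holomorphic at $h_j$, and the same holds for $J$. Moreover $I_v(h_j)=0$ and $J_v(h_j)\ne0$.
\item[(P2)] Near infinity, $I_z$ and $J_z$ are convergent Laurent series in $h^{-1/3}$. We have $I_z=O(|h|^\nu)$, and $J_z\sim ch^{-1/3}$ with $c\neq0$ if $z\not\equiv0$.
\item[(P3)] The map $z\mapsto J_z$ identifies the integral homology of the elliptic curve with its period lattice. If $z\equiv0$, then $I_z$ is a polynomial of degree at most $\kappa$.
\item[(P4)] The integrals $I$ of forms of degree at most $n$ have a basis $h^j\oint_\gamma\omega_k$, $3j+\deg\omega_k\le n$, where $\omega_1,\dots,\omega_4$ have degrees $1,2,2,3$. They thus form a space of dimension $n+\kappa$.
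\end{itemize}

Each critical level is a cubic with a single node, so vanishing cycles are primitive on the elliptic curve. Let $\delta$ vanish at $h_1$. The loop passes once through the saddle, so we may assume $\langle\gamma,\delta\rangle=1$. If $I$ is a polynomial, then (P1) at $h_1$ gives $I_\delta\equiv0$, and (P1) at $h_0$ gives $I\equiv0$. Hence $I\not\equiv0$ implies $F_\gamma\not\equiv0$.

By (P3), $F_z$ and $J_z$ depend only on the class of $z$ on the elliptic curve. For two such families put
\[
[A,B]=A_zB_{z'}-A_{z'}B_z,\qquad\langle z,z'\rangle=1 .
\]
This does not depend on the choice of $z,z'$, so it is single-valued. Let $\Delta=\prod_{j=0}^3(h-h_j)$.

\begin{lemma}\label{lem:W}
There are polynomials $D,M,Q$ with
\[
[J,J']=\frac D\Delta,\qquad [F,J]=\frac M{\Delta^\kappa},\qquad [F,F']=\frac Q{\Delta^{\kappa+1}},
\]
where $\deg D\le2$, $\deg M\le3\kappa+\nu-\frac43$ and $\deg Q\le2\kappa+2\nu+1$. Moreover $D\not\equiv0$, and $Q\not\equiv0$ if $I\not\equiv0$.
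\end{lemma}
\begin{proof}
Near $h_j$ take $z'=v$. By (P1), $F_v$ is holomorphic, and $F_z$ differs from $F_v\log(h-h_j)/(2\pi i)$ by a function with a pole of order at most $\kappa$. The logarithms cancel in each determinant, which gives the denominators. The degrees follow from (P2). If $D$ or $Q$ vanished identically, the kernel of $z\mapsto J_z$ or $z\mapsto F_z$ in complex homology would be a line invariant under $T_\gamma$ and $T_\delta$. There is no such line.
\end{proof}

\subsection{Conjugation of cycles}

We transport all cycles along the upper side of the real axis. In types I and II, let $\delta_j$ vanish at the saddle value $h_j$, with $\delta_1=\delta$. In type II let $\chi$ vanish at $h_3$.

Over a real regular value, complex conjugation acts on cycles by $z\mapsto\bar z$, and $I_{\bar z}=\overline{I_z}$, $J_{\bar z}=\overline{J_z}$. Conjugation exchanges the two sides of the axis. Therefore its action to the right of a critical value is its action to the left followed by $T_v$. By the Morse lemma, on both sides $\bar v=-v$ for a saddle and $\bar v=v$ for an extremum. On the elliptic curve there is, up to sign, only one primitive class with $\bar z=z$ and only one with $\bar z=-z$.

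Applying these rules at successive critical values, we can choose orientations with $\delta_j\equiv\delta$ and $\chi\equiv\gamma+\delta$, and we obtain
\begin{equation}\label{eq:conj}
\begin{array}{ll}
\bar\gamma=\gamma,\quad\bar\delta=-\delta-\gamma&\text{on }(-\infty,h_0),\\[2pt]
\bar\gamma=\gamma+\delta_1+\delta_2-\chi\equiv\delta&\text{on }\Sigma_3\text{ in type II},\\[2pt]
\bar\gamma=\gamma+\delta_1+\dots+\delta_j,\quad\bar\delta_k=-\delta_k&\text{on every other }\Sigma_j .
\end{array}
\end{equation}

\begin{lemma}\label{lem:XY}
We have $J>0$ on $(-\infty,h_1)$, and $X,Y>0$ on $\Sigma_j$ for $j\ge1$. At a saddle value $X\to+\infty$, and $Y$ has a finite positive limit from each side lying in the cut. At the maximum in type II, $Y\to+\infty$ and $X$ has finite positive one-sided limits.
\end{lemma}
\begin{proof}
On $(-\infty,h_1)$ the function $J$ is real analytic and has no zeros. The same is true of $B=iJ_\delta$ on $(h_0,h_3)$ in type II, and on $(h_0,\infty)$ otherwise. At a saddle value, $J+(B/2\pi)\log(h-h_j)$ is holomorphic. Since $J>0$ to the left of $h_1$, we get $B>0$, and then $X\to+\infty$ at each saddle value. The last line of~\eqref{eq:conj} gives $Y=jB/2$. Also $XY\ne0$ on the cut, because $\langle\gamma,\bar\gamma\rangle\neq0$ there.

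In type II we have $J_\chi=X$ on $\Sigma_2$ and $J_\chi=2X$ on $\Sigma_3$. Thus $J_\chi(h_3)>0$, and (P1) gives $Y\sim-(J_\chi/2\pi)\log|h-h_3|$. The remaining claims follow.
\end{proof}

Continuation to $\mathcal D$ is also used in~\cite{G01}. We include a proof.

\begin{lemma}\label{lem:D}
The functions $I$ and $J$ are holomorphic in $\mathcal D$, and $J\ne0$ there.
\end{lemma}
\begin{proof}
By (P1) and (P3), only the nonreal critical values in type III need attention. Let $v\equiv p\gamma+q\delta$ vanish at $h_2$ along a path in the upper half-plane. By symmetry it suffices to show $q=0$, for then $v\equiv\pm\gamma$.

Continue $\gamma$ from $h\ll0$ to $h\gg0$ along a large upper semicircle. The result is $z=T_v^{-1}\gamma\equiv(1-pq)\gamma-q^2\delta$, and~\eqref{eq:conj} gives
\begin{equation}\label{eq:pq}
\langle z,\bar z\rangle=(1-pq)(1-pq+2q^2).
\end{equation}

The real critical points have total index zero. So the cubic part of $H$ has one real linear factor, and we may take it to be $x^3+y^3$. As $h\to-\infty$, the rescaled level curve tends to $x^3+y^3=-1$. The primitive invariant class $\gamma$ becomes, up to sign, that of the real locus. This locus meets its image under $(x,y)\mapsto e^{2\pi i/3}(x,y)$ only at infinity, once and transversally. The map multiplies periods by $e^{4\pi i/3}$. Hence $J\sim c|h|^{-1/3}$ with $c>0$, and the lattice is asymptotic to $c|h|^{-1/3}\mathbb Z[e^{i\pi/3}]$.

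It follows that $J_z\sim ce^{i\pi/3}h^{-1/3}$ as $h\to+\infty$, and that $z,\bar z$ form a basis. This basis has the same orientation as $\gamma,\bar\gamma$, since $J_z$ and $J_\gamma$ both lie in the open first quadrant. Thus $\langle z,\bar z\rangle=1$. The two integer factors in~\eqref{eq:pq} are then equal, so $q=0$.
\end{proof}

\subsection{Two rules of signs}

The first lemma is a form of Petrov's count. The second is the variation-diminishing property of the Cauchy kernel~\cite{Karlin}.

\begin{lemma}\label{lem:count}
Let $-\infty\le a<b<\infty$. Let $\Phi\not\equiv0$ be holomorphic in $\Omega=(\mathbb C\setminus\mathbb R)\cup(a,b)$, real on $(a,b)$, and $O(|h|^e)$ at infinity, with $e\ge0$. Suppose that $\Phi$ is continuous up to the real axis, except at finitely many points where it grows at most like a power of a logarithm. Let $S$ be the total number of sign changes of $\Im\Phi$ within the rays of $\mathbb R\setminus(a,b)$. Then, counted with multiplicity, $\Phi$ has at most $S+e+1$ zeros in $\Omega$ if $a=-\infty$, and at most $S+e+2$ otherwise.
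\end{lemma}
\begin{proof}
If $\Im\Phi\equiv0$ on the axis, then $\Phi$ is a polynomial of degree at most $e$. Otherwise suppose that the bound fails. Take a real polynomial $\Pi$, of degree exceeding the bound, such that $\Phi/\Pi$ is holomorphic in $\Omega$. There is a real polynomial $q\not\equiv0$ with $q\Im\Phi/\Pi\ge0$ on the axis. Its degree is at most $S$ for one ray and at most $S+1$ for two. Cauchy's theorem in the upper half-plane gives $\int_{\mathbb R}q\Phi/\Pi=0$. But the imaginary part of this integral is positive.
\end{proof}

\begin{lemma}\label{lem:Descartes}
Let $-\infty<a<b\le\infty$, and let
\[
U(h)=C+\int_{\mathbb R\setminus(a,b)}\frac{\varphi(\tau)}{|\tau-h|}\,d\tau,\qquad a<h<b,
\]
where $C$ is real, $\varphi\not\equiv0$ is real and piecewise continuous, and the integral converges absolutely. Read $\varphi$ on $(b,\infty)$, then $C$, then $\varphi$ on $(-\infty,a)$. If this gives $S$ sign changes, then $U$ has at most $S$ distinct zeros.
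\end{lemma}
\begin{proof}
Suppose that $U$ vanishes at distinct points $z_0,\dots,z_S$, and put $\Pi=\prod(\tau-z_k)$. The variable $\xi=1/(z_0-\tau)$ increases in the order of reading, with $C$ placed at $\xi=0$. Choose a polynomial $p\not\equiv0$ of degree at most $S$ with $p(\xi)\varphi\ge0$ and $p(0)C\ge0$. Write $(\tau-z_0)^Sp(\xi)/\Pi=\sum\lambda_k/(\tau-z_k)$. Then $\sum\lambda_k=p(0)$, and
\[
0=\sum\lambda_kU(z_k)=p(0)C+\int p(\xi)\varphi(\tau)\frac{|\tau-z_0|^S}{|\Pi(\tau)|}\,d\tau>0,
\]
a contradiction.
\end{proof}

\section{Boundary values and the comparison argument}\label{sec:comparison}

In this section $H$ has type I or II, and $n\le4$. By (P3), $I_z'$ is constant when $z\equiv0$.

\subsection{An integral representation}

Put $\zeta_j=(\delta_1+\dots+\delta_j)/j$ and $m_j=j$ for $j=1,2,3$, with one exception: in type II put $\zeta_3=\gamma+\delta_1+\delta_2-\chi$ and $m_3=1$. Then $\zeta_j\equiv\delta$. The functions
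\[
U_j=\frac1i\bigl(I'J_{\zeta_j}-I'_{\zeta_j}J\bigr)
\]
are holomorphic in the upper half-plane, and~\eqref{eq:conj} gives
\begin{equation}\label{eq:ImG}
\Im G=\frac{m_jU_j}{2|J|^2}\qquad\text{on }\Sigma_j .
\end{equation}
Let $E=Y$ in type I and $E=X$ in type II.

\begin{proposition}\label{prop:rep}
There are real constants $C,r,\rho$ such that
\begin{equation}\label{eq:rep}
U_j(h)=C+\frac1\pi\int_{\mathbb R}\frac{\varphi_j(\tau)}{|\tau-h|}\,d\tau,\qquad h\in\Sigma_j,
\end{equation}
with the following densities:
\[
\begin{array}{c|cccc}
&(-\infty,h_1)&\Sigma_1&\Sigma_2&\Sigma_3\\\hline
\varphi_1&0&0&rY&rY+\rho E\\
\varphi_2&0&rY&0&\rho E\\
\varphi_3&\rho E&rY+\rho E&\rho E&0
\end{array}
\]
\end{proposition}
\begin{proof}
Put $e_j=\zeta_j-\zeta_{j+1}\equiv0$. Then $U_j-U_{j+1}=iI'_{e_j}J$, and $I'_{e_j}$ is constant. By~\eqref{eq:conj}, conjugation on $\Sigma_2$ changes the sign of $e_1$, and also of $e_2$ in type I. In type II it fixes $e_2=\chi-(\gamma+\zeta_2)$. Hence there are real $r,\rho$ with
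\[
U_1-U_2=rJ,\qquad U_2-U_3=\begin{cases}\rho J&\text{in type I},\\ i\rho J&\text{in type II}.\end{cases}
\]
By~\eqref{eq:ImG}, $U_j$ is real on $\Sigma_j$. By~\eqref{eq:conj}, $U_1$ is also real on $(-\infty,h_1)$. These facts determine $\Im U_j$ on the whole axis. It equals $\varphi_j$ to the right of $\Sigma_j$ and $-\varphi_j$ to the left.

The difference $U_j-\pi^{-1}\int\Im U_j(\tau)(\tau-h)^{-1}d\tau$ is real on the axis, has at most logarithmic singularities, and is $O(|h|^{1/3})$. By reflection it is a real constant. This constant does not depend on $j$, because $J$ and the integrals tend to zero as $h\to i\infty$.
\end{proof}

\subsection{Excluding a first crossing}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $g_3(h)$ be the Aronhold invariant of degree six of the ternary cubic $w^3H(x/w,y/w)-hw^3$. On a smooth level it vanishes exactly when the period lattice is square. Each monomial of this invariant has weight six in $w$, and $h$ has weight three. Hence $\deg g_3\le2$.

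On $\Sigma_0$ the lattice has the orthogonal basis $J,J_\delta$. By (P1), the ratio $|J_\delta|/J$ runs from $\infty$ to $0$. On $\Sigma_2$ it has the orthogonal basis $J_\chi=X$, $J_\delta=-iY$, and $Y/X$ runs from $0$ to $\infty$. Thus $g_3\not\equiv0$, and $g_3$ has one root in $\Sigma_0$, one in $\Sigma_2$, and no others.

On $\Sigma_1$ and $\Sigma_3$ we have $\langle\gamma,\bar\gamma\rangle=1$, so $X\pm iY$ is a basis. By Lemma~\ref{lem:XY}, $Y<X$ at the left end of $\Sigma_1$ and $X<Y$ at the left end of $\Sigma_3$. At a first zero of $X-Y$ the lattice would be square, giving a third root of $g_3$. This proves both inequalities.

On the same two intervals, Lemma~\ref{lem:W} reads
\[
XY'-X'Y=\frac{iD}{2\Delta}.
\]
So $Y/X$ has at most two critical points in $\Sigma_1\cup\Sigma_3$. One of them lies in $\Sigma_1$, because $Y/X$ tends to zero at both ends. Hence $X-\lambda Y$ has at most two zeros in $\Sigma_3$ and at most three in $\Sigma_1$. It is positive near both ends of $\Sigma_1$, so it changes sign there at most twice.
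\end{proof}

\subsection{Counting sign changes}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $U=U_j$ on $\Sigma_j$. By~\eqref{eq:ImG}, it suffices to count the sign changes of $U$. Formula~\eqref{eq:rep} defines $U$ for arbitrary $C,r,\rho$, and sign changes persist under small changes of these constants. We may therefore assume that $C,r,\rho,r+\rho$ are nonzero.

By Lemma~\ref{lem:XY}, $U/r\to+\infty$ on both sides of $h_2$, and $U/\rho\to+\infty$ on both sides of $h_3$. So no sign change occurs at these points. Let $S_j$ be the bound given by Lemma~\ref{lem:Descartes} on $\Sigma_j$. We divide by $\rho$, so that $\rho=1$, and show that $S_1+S_2+S_3\le4$.

If $r>0$, all densities are nonnegative. Then $S_1,S_3\le1$ and $S_2\le2$. Now let $r=-\lambda<0$. The signs for $U_2$ are $(+,C,-)$, so $S_2=1$. It remains to prove $S_1+S_3\le3$.

In type I, the signs for $U_1$ and $U_3$ are those of $(-\lambda,1-\lambda,C)$ and $(C,1-\lambda,1)$. Exactly one of the pairs $(-\lambda,1-\lambda)$ and $(1-\lambda,1)$ changes sign. Thus $S_1+S_3\le3$.

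In type II we use Theorem~\ref{thm:comparison}. If $\lambda\le1$, then $\varphi_3\ge0$. The density $\varphi_1$ is negative on $\Sigma_2$ and at the left end of $\Sigma_3$, and changes sign at most twice. If $\lambda>1$, then $\varphi_1\le0$, while $\varphi_3$ has signs $(+)$ or $(+,-,+)$. The resulting upper bounds for $(S_1,S_3)$ are
\[
\begin{array}{c|cc}
&C<0&C>0\\\hline
\lambda\le1&(2,1)&(3,0)\\
\lambda>1&(0,3)&(1,2)
\end{array}
\]
In each case $S_1+S_3\le3$.
\end{proof}

\section{Upper estimates in arbitrary degree}\label{sec:upper}

In this section $H$ is generic, $n\ge2$ and $I\not\equiv0$. We write $N(f)$ for the number of distinct zeros of $f$ in $\Sigma_0$.

\begin{lemma}\label{lem:III}
In type III, the function $F_\gamma$ has at most $3\kappa+2\nu-1$ zeros in $\mathcal D$, counted with multiplicity. If $M\not\equiv0$, then $N(F_\gamma)+N(M)\le5\nu-1$. If $M\equiv0$, then $N(F_\gamma)\le\nu$.
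\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:count} in $\mathcal D$ to $\Phi=(h-h_1)^\kappa F_\gamma/J$, with $e=\nu-\frac23$. On the cut,
\[
\Im\Phi=\frac{(h-h_1)^\kappa M}{2i\Delta^\kappa|J|^2}.
\]
Thus $S\le\deg M-N(M)$ if $M\not\equiv0$, and $S=0$ otherwise. Lemma~\ref{lem:W} completes the proof.
\end{proof}

\begin{lemma}\label{lem:product}
In types I and II, $N(F_\gamma)+N(F_\delta)\le5\nu+1$.
\end{lemma}
\begin{proof}
By~\eqref{eq:conj},
\[
\Re(F_\gamma F_\delta)=
\begin{cases}
-\frac12F_\gamma^2&\text{on }(-\infty,h_0),\\
|F_\gamma|^2&\text{on }\Sigma_3\text{ in type II},\\
\frac2j(\Im F_\gamma)^2&\text{on every other }\Sigma_j,\ j\ge1 .
\end{cases}
\]
The function $\Phi=i\Delta^\kappa(h-h_3)^\kappa F_\gamma F_\delta$ is real on $\Sigma_0$ and has at most logarithmic singularities. It is not identically zero, since $Q\not\equiv0$. Within the two rays, $\Im\Phi$ can change sign only at $h_2$. Apply Lemma~\ref{lem:count} with $S\le1$ and $e=3\kappa+2\nu-2\le5\nu-2$.
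\end{proof}

\begin{proposition}\label{prop:F}
In all three types, $N(F_\gamma)\le(9\nu+3)/2$.
\end{proposition}
\begin{proof}
Consider the open interval between two consecutive zeros of $F_\gamma$ in $\Sigma_0$. If $F_\delta$ vanishes at an endpoint, then $Q$ has a multiple root there. Hence, with at most $\deg Q$ exceptions, such an interval contains no root of $Q$ and $F_\delta\ne0$ at both ends.

On a nonexceptional interval the real function $iF_\delta/F_\gamma$ is monotone and unbounded at both ends. So it vanishes somewhere, and it equals $iJ_\delta/J$ somewhere. Thus both $F_\delta$ and $M$ vanish in the interval, and
\[
N(F_\gamma)\le1+\deg Q+\min\{N(F_\delta),N(M)\}.
\]
Since $\deg Q\le4\nu+1$, Lemmas~\ref{lem:III} and~\ref{lem:product} give $2N(F_\gamma)\le9\nu+3$.
\end{proof}

\section{Integrals with many zeros}\label{sec:lower}

Fix $m\ge1$, and let $n=6m$, so that $\kappa=2m$. We find an integral that is very flat at $h_1$ and still changes sign $m-1$ times. We then unfold its flat zero. The oscillation is that of a hypergeometric function with one large exponent difference, as in Klein's theorem~\cite{Klein}.

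\subsection{A degenerating family}

Let
\[
H_\varepsilon=x\bigl(y^2-(x+\varepsilon)(1-x)\bigr),\qquad t=-h .
\]
For small $\varepsilon>0$ this cubic has a minimum with value near $-4/27$, two saddles on the level $0$, and a maximum with value $h_3\sim\varepsilon^2/4$. For small $\lambda\ne0$, the cubic $H_\varepsilon+\lambda y$ is generic of type II. We use its cycles for $H_\varepsilon$ as well.

A loop around $0$ and $h_3$ acts by $T=T_\chi T_{\delta_2}T_{\delta_1}$. With $\eta=\delta_1+\delta_2-\chi$, we find
\[
T\gamma=\gamma+\eta\equiv\delta,\qquad T\eta=-\chi,\qquad T\chi=\eta .
\]
Hence $T^4\gamma=\gamma$, and $T$ has trace zero on the homology of the elliptic curve. For small $\varepsilon\ge0$, every integral over $\gamma$ therefore has an expansion
\[
f=\sum_{e\in\frac14\mathbb Z}c_et^e,\qquad h_3<|t|<\tfrac18 .
\]
Let $V_\varepsilon$ be spanned by the functions $t^j\iint x^k\,dx\,dy$, with $0\le j<\kappa$ and $0\le k\le2$, the integral being taken over the interior of the oval. They are integrals of forms of degree at most $n$.

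\begin{lemma}\label{lem:tail}
For small $\varepsilon\ge0$ we have $\dim V_\varepsilon=3\kappa$. There is a constant $K$, independent of $\varepsilon$, such that
\[
|c_e|\le K\,10^e\sum_{0\le e'\le\kappa}|c_{e'}|\qquad\text{for all }e\text{ and all }f\in V_\varepsilon .
\]
\end{lemma}
\begin{proof}
The $c_e$ are given by integrals over $|t|=1/10$ and are continuous in $\varepsilon$. So it suffices to show, for $\varepsilon=0$, that a combination $f$ of the generators with $c_e=0$ for $0\le e\le\kappa$ is the trivial combination. Since $f$ has moderate growth at $0$ and is bounded for $t>0$, no negative exponents occur. Thus $f=O(t^{\kappa+1/4})$.

Extend the generators by zero to $t>4/27$, and put $l=3j+k$. Two beta integrals show that the Mellin transform of the $l$-th generator is
\[
\sqrt\pi\,\frac{\Gamma(s+j)\Gamma(2s+2j+k+\frac32)}{\Gamma(3s+l+3)}
=p_l(s)\,\frac{\sqrt\pi\,\Gamma(s)\Gamma(2s+\frac32)}{\Gamma(3s+3\kappa+2)} .
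\]
In terms of rising factorials,
\[
p_l=a_l\,(3s+l+3)_{3\kappa-1-l},\qquad a_l=(s)_j\,(2s+\tfrac32)_{2j+k}.
\]
The root of the linear polynomial $a_{l+1}/a_l$ is a root of every $p_{l'}$ with $l'>l$, but not of $p_l$. So the $p_l$ are linearly independent. They have degree $3\kappa-1$.

The last quotient of gamma functions has $3\kappa$ poles in $\Re s>-\kappa-\frac14$, namely $0,-1,\dots,-\kappa$ and $-\frac34,-\frac54,\dots,-\kappa+\frac14$. The transform of $f$ is holomorphic there. The corresponding combination of the $p_l$ thus has $3\kappa$ roots, and is trivial.
\end{proof}

\subsection{The flattest integral}

Let $\varepsilon>0$. By (P1) at the two saddles, each nonzero element of $V_\varepsilon$ is asymptotic, as $t\to0^+$, to a multiple of a term of the sequence
\[
1,\quad t\log t,\quad t,\quad t^2\log t,\quad t^2,\quad\dots
\]
Choose a basis of $V_\varepsilon$ with distinct leading terms, and let $f_\varepsilon$ be its flattest element. Since $\dim V_\varepsilon=6m$, we have $f_\varepsilon=O(t^{3m}\log t)$.

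\begin{proposition}\label{prop:flat}
For some arbitrarily small $\varepsilon>0$, the function $f_\varepsilon$ changes sign at least $m-1$ times on the interval of ovals.
\end{proposition}
\begin{proof}
Put $g(u)=f_\varepsilon(h_3u)$. In this proof all derivatives are taken in $u$, so $F_\gamma=g^{(2m+1)}$. The function $g$ is recovered from $F_\gamma$ by repeated integration from $0$. In the disc $|u|<1/(8h_3)$ the family $F_z$ is singular only at $0$ and $-1$. At $0$ it is $O(u^{m-1}\log u)$. At $-1$ it is $O((1+u)^{-2m})$, and $F_\chi$ is holomorphic.

Let $\theta=u\,d/du$, and consider the hypergeometric equation
\begin{equation}\label{eq:hyp}
\theta^2\phi+u(\theta+a)(\theta+b)\phi=0,\qquad a=m+\tfrac14,\quad b=m+\tfrac34 .
\end{equation}
The functions $\Psi=u^{m-1}\phi$ have exponents $(m-1,m-1)$ at $0$, $(0,-2m)$ at $-1$, and $(\frac54,\frac74)$ at infinity. The three monodromy traces are $2,2,0$, as they are for the cycles. These traces force irreducibility and determine the representation in $SL_2(\mathbb C)$. So we can index the solutions as $\Psi_z$, compatibly with monodromy. In particular $\Psi_\chi$ is holomorphic at $-1$. The Wronskian $[\Psi,\Psi']$ is a nonzero multiple of $u^{2m-3}(1+u)^{-2m-1}$. We have
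\[
F_z=\alpha\Psi_z+u(1+u)\beta\Psi_z',\qquad
\alpha=\frac{[F,\Psi']}{[\Psi,\Psi']},\qquad
\beta=\frac{[\Psi,F]}{u(1+u)[\Psi,\Psi']},
\]
and the local orders above show that $\alpha,\beta$ are holomorphic in the disc.

Normalize $f_\varepsilon$ by $\max_{|u|\le3}(|\alpha|+|\beta|)=1$. Then all four branches of $g$ are bounded on $|u|=2$, uniformly in $\varepsilon$. Hence the coefficients $c_eh_3^e$ of $g$ are $O(2^{-e})$. For $e>\kappa$, Lemma~\ref{lem:tail} shows that they are $O(10^eh_3^{e-\kappa})$. Along a sequence $\varepsilon\to0$, the function $g$ therefore converges locally uniformly in $|u|>2$ to a series with exponents $e\le2m$.

The branches of $F_\gamma$ span all the $F_z$. By the maximum principle, $\alpha$ and $\beta$ converge to entire functions, not both zero. In the limit $F_z=O(|u|^{-5/4})$, since differentiation kills $u^{2m}$. Thus $\alpha=O(|u|^{1/2})$ and $\beta=O(|u|^{-1/2})$. So $\beta=0$ and $\alpha$ is a nonzero constant. Consequently $g$ converges on $(0,\infty)$ to a real function $g_*$ with
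\[
g_*^{(2m+1)}=u^{m-1}\phi,
\]
where $\phi\not\equiv0$ solves~\eqref{eq:hyp}. Moreover $g_*=O(u^{3m}\log u)$ at $0$ and $g_*=O(u^{2m})$ at infinity. These estimates may be differentiated.

For $0<s<m$, integration by parts gives
\begin{equation}\label{eq:Mellin}
\widehat\phi(s):=\int_0^\infty\phi\,u^{s-1}du=\prod_{k=m}^{3m}(k-s)\int_0^\infty g_*\,u^{s-3m-1}du .
\end{equation}
For $0<s<m-1$, equation~\eqref{eq:hyp} gives
\[
s^2\widehat\phi(s)=-(a-s-1)(b-s-1)\,\widehat\phi(s+1).
\]
Choose $s_0\in(0,1)$ with $\widehat\phi(s_0)\ne0$. The values of $\widehat\phi$ at $s_0,s_0+1,\dots,s_0+m-1$ alternate in sign. A Mellin transform has no more sign changes than the original function~\cite{Karlin}. By~\eqref{eq:Mellin}, $g_*$ changes sign at least $m-1$ times. So does $f_\varepsilon$ for small $\varepsilon$ in the sequence.
\end{proof}

\subsection{Separating the saddles}

\begin{proposition}\label{prop:lower}
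We have $Z(3,6m)\ge9m-2$.
\end{proposition}
\begin{proof}
Fix $\varepsilon$ as in Proposition~\ref{prop:flat}, and consider $H_\varepsilon+\lambda y$ for small $\lambda$. We start with an observation that also holds for $\lambda=0$. Suppose that a family $F_z$ is $O(|h|^{-2/3})$ at infinity, that $F_v$ is holomorphic where $v$ vanishes, and that $[F,J]=0$. Then $F=0$. Indeed, $F_z/J_z$ is then independent of $z$, entire, and tends to zero at infinity.

For $\lambda\neq0$ the map $I\mapsto M/i$ is therefore injective. Its domain has dimension $4\kappa$ by (P4), and its values are real polynomials of degree less than $4\kappa$. So it is onto. For $1\le l\le\kappa$, let $I^\lambda$ be the integral with $M=ih^{\kappa-l}$. Its family $F$ satisfies
\[
[J,J']\,F_z=[F,J']\,J_z-[F,J]\,J_z' .
\]
As in Lemma~\ref{lem:W}, $L_\lambda=\Delta^{\kappa+1}[F,J']$ is a polynomial of bounded degree.

The polynomials $L_\lambda$ stay bounded as $\lambda\to0$. Otherwise, divide by their norms and pass to a limit. This gives a nonzero family with $[F,J]=0$. By the maximum principle near $h_0$, $0$, $h_3$ and infinity, it satisfies the other hypotheses of the observation, a contradiction.

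So the families $F$ converge along a sequence $\lambda\to0$, which we take common to all $l$. By (P1), the Taylor coefficients of $I^\lambda$ at $h_0$ of orders $1,\dots,\kappa$ are fixed multiples of the polar coefficients of $F_\delta$ there. Hence $I^\lambda$ converges on $(h_0,0)$ to a function $g_l$. In the limit,
\[
F_\gamma J_\delta-F_\delta J=\frac{i\,h^{-\kappa-l}}{(h-h_0)^\kappa(h-h_3)^\kappa}.
\]
At $h=0$ the functions $F_\delta,J_\delta$ are holomorphic, $J_\delta\ne0$, and $J=O(\log t)$. Thus $F_\gamma\sim ct^{-\kappa-l}$ with $c\ne0$. After $\kappa+1$ integrations, $g_1$ is asymptotic to a nonzero multiple of $\log t$, and $g_l$ to a nonzero multiple of $t^{1-l}$ for $l\ge2$.

The chosen basis of $V_\varepsilon$, followed by $g_1,\dots,g_\kappa$, gives a list of $4\kappa$ functions. Order it to start with $f_\varepsilon$, so that each function dominates the preceding one as $t\to0^+$. Add to $f_\varepsilon$ small multiples of the others in turn, each with the sign that reverses the sign of the sum near $t=0$. Every step keeps the existing sign changes and creates a new one. The result has at least $(m-1)+(4\kappa-1)=9m-2$ sign changes. It is a limit of integrals of forms of degree at most $6m$ for $H_\varepsilon+\lambda y$, so these integrals eventually have as many.
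\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\in\{3,4\}$ and $I\not\equiv0$. First let $H$ be generic. In types I and II, apply Lemma~\ref{lem:count} to $G$, with $e=\nu-\frac23$ and with $S\le4$ from Theorem~\ref{thm:four}. It shows that $I'$ has at most $\lfloor\nu+\frac{13}3\rfloor=n+2$ zeros in $\mathcal D$. In type III, Lemma~\ref{lem:III} shows that $I''$ has at most $\lfloor2\nu+2\rfloor=n+1$ zeros in $\mathcal D$. Both counts include multiplicity.

An arbitrary cubic with a center is a limit of generic cubics of a single type. The integrals converge uniformly on a complex neighborhood of any compact subinterval of $(h_0,h_1)$. By Hurwitz's theorem, followed in type III by Rolle's theorem, $I'$ has at most $n+2$ zeros in $(h_0,h_1)$, counted with multiplicity. (If $I''\equiv0$, then $I'$ is a nonzero constant.) Since $I(h_0)=0$, the same bound holds for $I$. The lower bounds are~\eqref{eq:known}.
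\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound follows from Proposition~\ref{prop:lower}, since $Z(3,n)$ is nondecreasing in $n$.

Let $I\not\equiv0$ have $k$ distinct zeros. Add a small multiple of $\oint y\,dx$, which does not vanish, choosing the sign that splits at least half of the zeros of even order. The new integral changes sign at least $k$ times. This persists when $H$ is replaced by a nearby generic cubic. Since $I(h_0)=0$, Rolle's theorem and Proposition~\ref{prop:F} give
\[
k\le N(F_\gamma)+\kappa\le\frac{11\nu+3}2=\frac{11n+20}6 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saddles}]
Let $L$ be the number of sign changes of $I$ on $(-\infty,h_0)$. It is finite by (P2). The function $iI_\delta$ is holomorphic off $(-\infty,h_0]$ and real on $(h_0,\infty)$. By~\eqref{eq:conj}, its imaginary part on the ray is $-I/2$. Cauchy's formula shows that $F_\delta(h)$ is a nonzero multiple of
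\[
\int_{-\infty}^{h_0}\frac{I(\tau)}{(h-\tau)^{\kappa+2}}\,d\tau .
\]
This kernel is strictly sign-regular~\cite{Karlin}, so $F_\delta$ has at most $L$ distinct zeros on $(h_0,\infty)$.

On $\Sigma_j$ we have $\Im I=\frac i2(I_{\delta_1}+\dots+I_{\delta_j})$, whose derivative of order $\kappa+1$ is $\frac{ij}2F_\delta$. By Rolle's theorem on the three closed intervals, $\Im I$ has at most $3(\kappa+1)+L$ zeros on $[h_1,\infty)$. It is continuous and vanishes at $h_1$. So it changes sign at most $3\kappa+2+L$ times.

By Lemma~\ref{lem:count} with $e=\nu$, the function $I$ has at most $4\kappa+3+L$ zeros in $\mathcal D$. At least $L+1$ of them lie in $(-\infty,h_0]$. This leaves at most $4\kappa+2$ in $(h_0,h_1)$.
\end{proof}

\end{document}
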